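# Semistable reduction and the six operations for overconvergent isocrystals without Frobenius structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the semistable reduction theorem for overconvergent isocrystals with no Frobenius structure, assuming only that their exponents along curves lie in a group of non-Liouville numbers. It follows that their rigid cohomology is finite dimensional on any variety. We then show that the arithmetic $\mathscr D$-modules satisfying this condition on exponents are stable under Grothendieck's six operations.

## Introduction

The finiteness theorems of $p$-adic cohomology are usually proved for coefficients with a Frobenius structure. Some hypothesis is needed, since the Kummer isocrystal $t^\alpha$ on $\mathbb G_m$ has infinite dimensional cohomology when $\alpha$ is a Liouville number. This paper shows that it is enough to exclude Liouville numbers along curves. There are three goals.

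- (G1) Prove semistable reduction without Frobenius structure.
- (G2) Deduce the finiteness of rigid cohomology in every dimension.
- (G3) Show that the condition on exponents defines a category of coefficients stable under the six operations.

For $F$-isocrystals, (G1) is Shiho's conjecture, proved by Kedlaya [K2]. A second proof is given in [K5], and an analogue over Laurent series fields in [Li]. Without Frobenius structure, the case of curves follows from the work of Christol–Mebkhout [CM] and Kedlaya [K3, K4]. Shiho [S1] showed that logarithmic extensions exist once the monodromy along the boundary is right. In [S2] and [Car], the existence of an alteration achieving this is a hypothesis.

For $F$-isocrystals, (G2) is the main theorem of [K1]. On curves it is known under non-Liouville conditions [CM, Cr]. For smooth proper morphisms, where no boundary intervenes, see Qin's proof of Berthelot's conjecture [Qi].

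As for (G3), Abe [Abe, §5] sets out the six operations and Poincaré duality subject to coherence hypotheses. In the presence of Frobenius, these hypotheses are supplied by the overholonomicity theorem of Caro–Tsuzuki [CT]. Without Frobenius, Caro [Car] placed the potentially semistable isocrystals inside a larger class which is stable under the operations. We prove that no enlargement is needed.

We now state the results. Fix an *admissible* group $\Sigma\subset\mathbb Z_p$ (see 0.2), for example $\mathbb Z_{(p)}$ or $\overline{\mathbb Q}\cap\mathbb Z_p$. On a curve, an overconvergent isocrystal satisfies the Robba condition at infinity after a finite covering, and it then has exponents. An overconvergent isocrystal on a variety *has exponents in $\Sigma$* if these exponents lie in $\Sigma$ for every curve mapping to the variety (see 2.2).

**Theorem 5.7.** — *Let $E$ be an overconvergent isocrystal with exponents in $\Sigma$ on an integral variety $X$. There is a generically étale alteration $X'\to X$, with $X'$ the complement of a strict normal crossing divisor in a smooth projective variety $\overline X'$, such that $E|_{X'}$ extends to a locally free log convergent isocrystal on $\overline X'$ with exponents in $\Sigma$.*

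**Theorem 6.2.** — *If $E$ has exponents in $\Sigma$ on a variety $X$, then $H^i_{\rm rig}(X,E)$ is finite dimensional for all $i$.*

**Theorem 6.5.** — *On realizable varieties, the overholonomic complexes with exponents in $\Sigma$ are stable under $g_+$, $g_!$, $g^+$, $g^!$, duality and tensor product. They include every overconvergent isocrystal with exponents in $\Sigma$ on a smooth realizable variety.*

The outline of the proof of Theorem 5.7 is taken from [K2]. One works locally on the space of valuations, inducts on the transcendence defect, and follows a path in a Berkovich disc. The use of Tannakian groups to control wild ramification goes back to André's proof of the local monodromy theorem and to [K4].

The new difficulty is one of uniformity. Ramification at a valuation is the derivative, at the boundary, of the logarithm of a radius of convergence. A Frobenius structure makes this function scale invariant, and so linear on an interval independent of the valuation. Without one, the interval may shrink as the valuation varies. We replace scale invariance by two results. Proposition 1.4 obtains uniform linearity from the discreteness of the coefficient field, provided the ramification is bounded below. Proposition 4.2 treats the remaining case by passing to a limit of Frobenius antecedents.

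Theorem 6.5 needs one more idea: an exponent outside $\Sigma$ can be turned into a Liouville number by a twist that preserves finiteness.

The paper is arranged as follows. §1 concerns radii of convergence, and §2 concerns exponents. In §3 we reduce local semistable reduction to the solvability of an algebraic group, and settle monomial valuations. §4 contains the limit argument. We reach (G1) in §5, and (G2) and (G3) in §6.

### Notation

**0.1.** Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$ with perfect residue field $k$. We write $\nu$ for the valuation with $\nu(p)=1$ on any valued extension of $\mathbb Q_p$, and put $|\cdot|=p^{-\nu}$.

A variety is a reduced separated $k$-scheme of finite type. *Isocrystal* means overconvergent isocrystal, and *$\nabla$-module* means vector bundle with integrable connection. Over a perfect extension $k'$ of $k$, the coefficient field is $K\otimes_{W(k)}W(k')$. In §§2, 3 and 5, the field $k$ is algebraically closed unless stated otherwise, and we make finite extensions of $K$ without comment.

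**0.2.** For $\alpha\in\mathbb Z_p$, let $\langle\alpha\rangle_h$ be the least absolute value of an integer congruent to $\alpha$ modulo $p^h$. The number $\alpha$ is *Liouville* if $\alpha\notin\mathbb Z$ and $\liminf\langle\alpha\rangle_h/h<\infty$.

A group $\Sigma$ is *admissible* if it contains no Liouville number and is the intersection of $\mathbb Z_p$ with a $\mathbb Q$-subspace of $\mathbb Q_p$ containing $1$. Then $\Sigma/\mathbb Z$ is divisible. Any subgroup of $\mathbb Z_p$ which contains $\mathbb Z$ and no Liouville number lies in an admissible group.

**0.3.** For a convex set $S\subset\mathbb R^n$, let $A(S)$ be the polyannulus $\{(\nu(t_1),\dots,\nu(t_n))\in S\}$. Each $\mathbf r\in S$ defines a Gauss point of $A(S)$. In a Tannakian category, $\langle M\rangle$ is the subcategory of subquotients of tensor constructions on $M$.

## 1. Radii of convergence

This section collects what we need about radii. Its main result is Proposition 1.4.

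**1.1.** Let $H_0$ be a complete extension of $\mathbb Q_p$, and let $H$ be the completion of $H_0(x)$ for a Gauss norm. Write the intrinsic subsidiary radii of a differential module $V$ of rank $d$ over $H$ as $p^{-f_1}\le\dots\le p^{-f_d}\le1$, and put $f(V)=f_1$. We use the following facts from [K3].

(a) The $p^{-f_i}$ are the relative radii of convergence of an optimal basis of horizontal sections on the generic disc (11.9.2).

(b) The $f_i>1/(p-1)$ are given by the Newton polygon attached to a cyclic vector. For these, $d!\,(f_i-\frac1{p-1})\in\nu(H^\times)$ (6.5.3).

(c) Let $\varphi$ be the map $x\mapsto x^p$. If $f(V)<1/(p-1)$, there is a unique *antecedent* $V'$ with $\varphi^*V'=V$ and $f(V')<p/(p-1)$. It satisfies $f(V')=pf(V)$. Antecedents also exist on closed discs (10.4.2, 10.4.4). In $\varphi_*V$, each $f_i<1/(p-1)$ is replaced by $pf_i$ and $p-1$ copies of $p/(p-1)$. Each other $f_i$ is replaced by $p$ copies of $f_i+1$ (10.5.1).

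(d) On a disc or an annulus, $f_1+\dots+f_i$ is a convex piecewise affine function of $u=\nu(x)$, with slopes in $\frac1{d!}\mathbb Z$ (11.3.2). On a disc, horizontal sections at any point of $\{\nu(x)\ge u\}$ have radius at least $p^{-u-f(u)}$ (Dwork's transfer theorem). Hence
$$u'+f(u')\le\max\{u',\,u+f(u)\}\qquad(u<u').$$

(e) On the disc $\nu(x)\ge u_0$, suppose that $\sum_{j\le i}(u+f_j(u))$ is constant near $u_0$ and that $f_i(u_0)>f_{i+1}(u_0)$. Then on $\nu(x)>u_0$ the module is a direct sum separating the first $i$ radii (12.4.1).

(f) After a finite tame extension of $H$, the module $V$ is a direct sum of modules $V'$, each satisfying $f(V')=0$ or $f(\operatorname{End}V')<f(V')$ (10.6.7).

For a $\nabla$-module $P$ on $A(S)$, let $f_{t_i}(P,\mathbf r)$ be the above invariant for $\partial/\partial t_i$ at the Gauss point $\mathbf r$. Put $f(P,\mathbf r)=\max_if_{t_i}(P,\mathbf r)$. These functions are convex, being upper limits of normalized logarithms of Gauss norms. Around any point lying over $\mathbf r$, the Taylor series converges on the polydisc of relative radius $p^{-f(P,\mathbf r)}$. We call $P$ *tame* if $f(P,\cdot)=0$. This is the Robba condition.

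**1.2 Lemma.** — *Let $R$ be a commutative Banach $\mathbb Q_p$-algebra. Let $P$ be a finite projective module with $R$-linear connection on the circle $|x|=\rho$ over $R$. The invariants $f_i$ of the fibres of $P$ are continuous on the Berkovich spectrum of $R$.*

*Proof.* By density and clearing denominators, some section of $P$ is a cyclic vector at a given point. It remains cyclic nearby, and its Newton polygon varies continuously. So $\max\{f_i,1/(p-1)\}$ is continuous by 1.1(b). Applying this to $\varphi^h_*P$ and using 1.1(c), we find that $\max\{f_i,p^{-h}/(p-1)\}$ is continuous. Now let $h\to\infty$. ∎

**1.3 Lemma.** — *Let $V$ be a differential module, in one or several variables, over the field of a Gauss point. Suppose $f(V)>0$. Let $B\subset\operatorname{End}V$ be the largest submodule with $f(B)<f(V)$. Then the commutant of $B$ in $\operatorname{End}V$ is commutative.*

*Proof.* We may make a finite tame extension. Fix a variable $t_i$, and decompose $V=\bigoplus V_a$ for $\partial/\partial t_i$ as in 1.1(f). Then $f_{t_i}(\operatorname{End}V_a)<f(V)$ for all $a$.

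Any nonzero submodule of $\operatorname{Hom}(V_a,V_b)$ generates it under $\operatorname{End}V_a$ and $\operatorname{End}V_b$. So either $f_{t_i}(\operatorname{Hom}(V_a,V_b))<f(V)$, or every constituent of this module has $f_{t_i}=f(V)$. The first condition is an equivalence relation, and we group the $V_a$ into its classes.

The other derivations preserve this coarser decomposition. Indeed, their off-diagonal parts are horizontal for $\partial/\partial t_i$, and so vanish. Thus the decompositions for the various $i$ have a common refinement $V=\bigoplus V'_a$. Now $B$ contains $\bigoplus\operatorname{End}V'_a$, whose commutant is commutative. ∎

**1.4 Proposition.** — *There is $\kappa>0$, depending only on $d$ and $K$, with the following property. Let $P$ be a $\nabla$-module of rank $d$ over $K$, on a polyannulus containing the Gauss points $\varepsilon\mathbf w$ for $0<\varepsilon\le\varepsilon_0$. Let $x$ be one of the coordinates, and put $f(\varepsilon)=f_x(P,\varepsilon\mathbf w)$. Assume $f(0^+)=0$ and $f(\varepsilon_0)<1/(p-1)$. Then for each $\varepsilon\le\varepsilon_0$, either $f$ is linear on $(0,\varepsilon]$, or*
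$$f(\varepsilon)\le(\varepsilon/\varepsilon_0)^{1+\kappa}.$$

*Proof.* Let $e$ be the absolute ramification index of $K$, and put $N=d!\,e(p-1)$. The function $f$ is convex, and it is strictly increasing where it is positive. So for all but countably many $\varepsilon$ with $f(\varepsilon)>0$, there is an $h$ such that
$$\frac1{p-1}<p^hf(\varepsilon)<\frac p{p-1}.$$
Applying 1.1(b) to the $h$-th antecedent gives
$$f(\varepsilon)\in p^{-h}N^{-1}\mathbb Z+\varepsilon\sum_i\mathbb Qw_i .$$

For fixed $h$, this part of the graph of $f$ lies in a countable union of lines. Outside a countable set, each of its points is a limit of other points of the graph on the same line. That line is then the tangent, if $f$ is differentiable there. So for almost all such $\varepsilon$,
$$\varepsilon f'(\varepsilon)-f(\varepsilon)\in p^{-h}N^{-1}\mathbb Z,\qquad p^{-h}>f(\varepsilon)/2 .$$

By convexity, $\varepsilon f'-f$ is nonnegative and nondecreasing. If $f$ is not linear on $(0,\varepsilon]$, this function is positive on $[\varepsilon,\varepsilon_0]$. It is therefore at least $\kappa f$ almost everywhere on that interval, where $\kappa=1/(2N)$. Integrating, we get $f(\varepsilon)\le(\varepsilon/\varepsilon_0)^{1+\kappa}f(\varepsilon_0)$. ∎

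## 2. Exponents and local modules

Here we state our hypothesis precisely. We then show that, under it, semistability reduces to tameness on polyannuli.

**2.1.** Let $\mathcal R$ be the Robba ring in a variable $\tau$. A differential module over $\mathcal R$ is *solvable* if $f\to0$ at the boundary. Its $f_i$ are then linear near the boundary, and their coefficients are its *slopes*.

Finite separable extensions of $k((\tau))$ lift uniquely to coverings of $\mathcal R$. So a Galois representation $\chi$ with finite image gives a solvable module $W_\chi$. The next two theorems hold whether or not the coefficient field is discretely valued. See also [K5, §1].

(a) Every solvable module becomes tame on such a covering [K3, 22.1.4].

(b) The slopes of $W_\chi$ are the upper numbering breaks of $\chi$ [K3, 19.4.1].

On a tame module of rank $d$ over a closed polyannulus, $\mu_{p^\infty}^n$ acts through Taylor series. For $n=1$, the Dwork–Robba bound shows that the elements of $\mu_{p^h}$ act with norm $O(p^{(d-1)h})$.

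A tuple $(\alpha_1,\dots,\alpha_d)$ of elements of $\mathbb Z_p^n$ is an *exponent* if, for each $h$, there are sections $e_{h,1},\dots,e_{h,d}$ with two properties. First, $\zeta e_{h,i}=\zeta^{\alpha_i}e_{h,i}$ for $\zeta\in\mu_{p^h}^n$. Second, at all Gauss points, $|e_{h,i}|$ and $|e_{h,1}\wedge\dots\wedge e_{h,d}|^{-1}$ are bounded by $p^{O(h)}$. We use the following results ([CM], [K3, Ch. 13], and [Ga], [Wa] for $n>1$).

(c) Exponents exist. For $n=1$, two exponents $\alpha,\alpha'$ are *weakly equivalent*: $\langle\alpha_i-\alpha'_i\rangle_h=O(h)$ after a permutation depending on $h$. If no difference $\alpha_i-\alpha_j$ is Liouville, then $\alpha$ and $\alpha'$ agree modulo $\mathbb Z$, up to order.

(d) Suppose that a tame module on an open polyannulus has exponents with no Liouville difference in any coordinate. Then it has a basis on which the $t_i\partial/\partial t_i$ act by commuting constant matrices, whose eigenvalues are the exponents.

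If these eigenvalues lie in $\Sigma$, the module is called *$\Sigma$-unipotent*. Equivalently, it is a successive extension of Kummer modules $t^\alpha$ with $\alpha\in\Sigma^n$. Its Tannakian group is commutative.

**2.2 Definition.** — A solvable module over $\mathcal R$ is *potentially $\Sigma$-unipotent* if it becomes $\Sigma$-unipotent on a covering as in 2.1. An isocrystal $E$ on $X$ *has exponents in $\Sigma$* if, for every smooth curve $C\to X$ over $k$, the local modules of $E|_C$ at infinity are potentially $\Sigma$-unipotent. For perfect $k$, we require this over $\bar k$.

By 2.1(a) and (d), this is a condition on exponents alone. It is stable under pull-backs, subquotients, tensor operations and finite étale push-forwards.

*A tame, potentially $\Sigma$-unipotent module $P$ is $\Sigma$-unipotent.* To see this, assume that $P$ is irreducible. On a covering it contains a Kummer module. Since $\Sigma/\mathbb Z$ is divisible, that module is the pull-back of some $\tau^\beta$ with $\beta\in\Sigma$. Hence $P\cong\tau^\beta\otimes W_\chi$. By 2.1(b), $\chi$ is tamely ramified, so $W_\chi$ is a Kummer module with rational exponent.

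**2.3 Lemma.** — *If $E$ has exponents in $\Sigma$, so does its base change to any algebraically closed $k'\supset k$.*

*Proof.* Take a curve over $k'$ mapping to $X$, and a point at infinity. By 2.1(a) we may assume that the local module is tame. Spread the curve, the point and a parameter $\tau$ over a smooth affine $k$-variety $S$ with $k(S)\subset k'$. Let $\mathcal S$ be a formal lift of $S$.

We obtain a module $P$ on $\mathcal S_K\times\{\delta\le|\tau|<1\}$ whose generic fibre is tame. The norm on that fibre is the supremum norm over $\mathcal S_K$. So every fibre is tame, and $\mu_{p^h}$ acts on $P$, over each closed subannulus, with norm $p^{O(h)}$.

By 2.2, the fibre at a $K$-point of $\mathcal S$ is $\Sigma$-unipotent. It thus has a basis of eigenvectors for $\mu_{p^\infty}$, with characters $\alpha_i\in\Sigma$. Lift these to sections $e_i$ of $P$ over a closed subannulus, and put
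$$e_{h,i}=p^{-h}\sum_{\zeta\in\mu_{p^h}}\zeta^{-\alpha_i}\,\zeta e_i .$$
These sections specialize to the given basis, so the Gauss norms of their exterior product are bounded below. Hence $(\alpha_i)$ is an exponent of the generic fibre, and 2.1(d) applies. ∎

**2.4.** For an open convex cone $\sigma\subset\mathbb R^n_{>0}$, let $\mathcal C(\sigma)$ be the category of germs at $\mathbf r=0$ of $\nabla$-modules $P$ on $A(\sigma)$ such that $f(P,\mathbf r)\to0$ as $\mathbf r\to0$. As finite extensions of $K$ are allowed, this is a Tannakian category over $\overline K$.

Let $Y$ be smooth and affine, with étale coordinates $t_1,\dots,t_n$ vanishing at a point $y$. Assume that the divisors $Z_i=\{t_i=0\}$ are irreducible. Realize an isocrystal on $Y\setminus\bigcup Z_i$ on a lift of $Y$, and restrict it to the tube of $y$. This gives its *local module* $M\in\mathcal C(\mathbb R^n_{>0})$.

Suppose that $t_i=u_i\,t'^{\,a_i}$ in other coordinates $t'$, with $u_i\in k[[t']]^\times$. The local module for $t'$ is then the pull-back of $M$ by the map obtained by lifting the $u_i$ to $W(k)[[t']]$. The choice of lifts does not matter, because of the Taylor isomorphism:

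> (T) Two maps into a region where $f(P,\cdot)<1$, whose coordinates have ratios congruent to $1$ modulo $p$, give isomorphic pull-backs of $P$.

**2.5.** We recall three results of Shiho [S1, §§2–3]. An isocrystal has *$\Sigma$-unipotent monodromy* along $Z_1$ if its local module on the generic transversal curve is $\Sigma$-unipotent. This notion is independent of the coordinates. Put $Z_1^\circ=Z_1\setminus\bigcup_{i>1}Z_i$.

(a) In this case, on $]Z_1^\circ[\,\times\{\delta<|t_1|<1\}$, the module is a successive extension of pull-backs from the first factor, twisted by $t_1^\alpha$ with $\alpha\in\Sigma$. Here the tube is taken in a lift of $Z_1$.

(b) Over any closed subannulus, the same holds with $]Z_1^\circ[$ replaced by a suitable strict neighbourhood.

(c) An isocrystal with $\Sigma$-unipotent monodromy along a strict normal crossing divisor extends to a locally free log convergent isocrystal with exponents in $\Sigma$.

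**2.6 Proposition.** — *In the situation of 2.4, let $E$ have exponents in $\Sigma$.*

(i) *$M$ is tame if and only if $E$ has $\Sigma$-unipotent monodromy along every $Z_i$.*

(ii) *Suppose $E$ has $\Sigma$-unipotent monodromy along $Z_1,\dots,Z_e$. There is an $N$ such that, for $i\le e$, we have $f_{t_i}(M,\mathbf r)=0$ for all small $\mathbf r$ with $r_i\ge N(r_{e+1}+\dots+r_n)$.*

(iii) *$\Sigma$-unipotent monodromy along the boundary is preserved by pull-back under morphisms of smooth varieties with strict normal crossing boundary.*

(iv) *Every tame object of $\langle M\rangle$ is $\Sigma$-unipotent.*

*Proof.* Functions on a strict neighbourhood of $]Y\setminus\bigcup Z_i[$ expand at $y$ into Laurent series in $t$. Their Gauss norms extend continuously to $\mathbf r\in\mathbb R^n_{\ge0}$. On the $i$-th axis they are the Gauss norms of the generic curve transversal to $Z_i$. So the functions $f_{t_j}(M,\cdot)$ are convex on a small closed simplex.

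Suppose the monodromy along $Z_i$ is $\Sigma$-unipotent. By 2.5(a), $f(M,\cdot)$ is constant on the $i$-th axis, so it is zero there. Convexity gives the "if" part of (i). By 2.5(b) and convexity, $f_{t_i}$ vanishes on a cone around that axis. Convexity once more gives (ii).

Conversely, suppose $M$ is tame. By Lemma 1.2, $f_{t_i}$ vanishes on the $i$-th axis. Then 2.2 and 2.3 complete the proof of (i).

For (iii), let $t_1,\dots,t_m$ define the boundary near a point. By (i), the Taylor isomorphism converges for $|t_i'/t_i-1|<1$ ($i\le m$) and $|t'_i-t_i|<1$ ($i>m$). A lift of the morphism carries polydiscs of relative radius $1$ into such polydiscs. So the pull-back is tame, and (i) applies.

For (iv), let $(\alpha_i)$ be an exponent of a tame $P\in\langle M\rangle$ on a closed polyannulus. Let $a\in\mathbb Z_{>0}^n$ span a ray through the interior of its set of radii. Restrict $P$ to the curve $t_j=y_j\tau^{a_j}$ over $\overline{k(y_1,\dots,y_n)}$. This preserves the Gauss norms on the ray, so $(a\cdot\alpha_i)_i$ is an exponent of the restriction. The restriction is $\Sigma$-unipotent by 2.2 and 2.3. Hence $a\cdot\alpha_i\in\Sigma$ by 2.1(c). These $a$ span $\mathbb Q^n$, so $\alpha_i\in\Sigma^n$, and 2.1(d) applies. ∎

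## 3. Local monodromy groups

We formulate semistable reduction at a valuation. For valuations of height one, we reduce it to a statement about algebraic groups.

**3.1.** Let $X$ be integral and affine of dimension $n$, and let $F$ be an algebraic closure of $k(X)$. Let $v$ be a valuation of $F$ which is trivial on $k$ and has residue field $k$.

A *chart* at $v$ is a transcendence basis $t=(t_1,\dots,t_n)$ of $F$ with all $v(t_i)>0$. The henselization $k\{t\}$ of $k[t]$ at the origin embeds canonically in the valuation ring of $v$. An element of $F$ is *monomial* in $t$ if it is a unit of $k\{t\}$ times a Laurent monomial. A chart $t'$ *refines* $t$ if every $t_i$ is monomial in $t'$, with nonnegative powers.

By de Jong's theorem [dJ], any finitely many elements of $F^\times$ are monomial in some refinement, with nonnegative powers for those in the valuation ring. In particular, any two charts have a common refinement.

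We only consider charts with $\mathcal O(X)\subset k\{t\}[1/t_1\cdots t_n]$. An isocrystal $E$ on $X$ then has a local module $M_t$. Refining the chart pulls this module back, and preserves tameness.

**3.2 Theorem.** — *If $E$ has exponents in $\Sigma$, there is a chart $t$ at $v$ for which $M_t$ is tame.*

The proof ends in 5.6. In the rest of this section $v$ is real valued. If $\sigma$ is an open cone containing $v(t)\in\mathbb R^n_{>0}$, then the polyannulus of some refinement maps into $A(\sigma)$. Indeed, choose a rational cone inside $\sigma$ with $v(t)$ in its interior, and apply 3.1 to the monomials defining it.

**3.3 Lemma.** — *A rank one object $\mathcal L$ of $\mathcal C(\mathbb R_{>0}^n)$ becomes tame on a refinement of $t$.*

*Proof.* Line bundles on closed polyannuli are trivial [vdP]. So on a closed box, $\mathcal L$ is given by a closed form
$$\alpha\cdot d\log t+\sum_m g_m(t^m)\,d\log t^m .$$
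Here $m$ runs over the primitive vectors of $\mathbb Z^n$, and $g_m(z)\in zK[[z]]$ converges on a disc. Let $\mathcal L_0$ and $\mathcal L_m$ be the modules defined by the individual terms.

On a smaller box, all but finitely many terms have small primitives. They, and their sum, define trivial modules. The function $f(\mathcal L_0,\cdot)$ is constant. By 1.1(d), where $f(\mathcal L_m,\cdot)$ is positive its gradient is a positive multiple of $-m$. So at a general point, the positive values among these functions are distinct. By continuity,
$$f(\mathcal L,\cdot)=\max\Bigl\{f(\mathcal L_0,\cdot),\ \max_mf(\mathcal L_m,\cdot)\Bigr\}.$$

Apply this formula to the trivial module. It shows that a change of trivialization changes each $\mathcal L_m$ by a tame module, which by 1.1(d) is trivial on the corresponding disc. Hence the functions $f(\mathcal L_m,\cdot)$ do not depend on the box, and they tend to $0$ at the origin. Likewise $\mathcal L_0$ is tame. If $m\cdot\mathbf r\ge0$, then $f(\mathcal L_m,\mathbf r)\le f(\mathcal L_m,\lambda\mathbf r)$ for $0<\lambda<1$, and so $f(\mathcal L_m,\mathbf r)=0$.

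Fix a box $Q$ around a small multiple of $v(t)$. Only finitely many $\mathcal L_m$ fail to be tame on $Q$. For each of them, $d+g_m\,dz/z$ is defined on a disc of radius greater than $1$, and has $f=0$ at radius $1$. It is therefore a rank one isocrystal on $\mathbb A^1_k$. Such an isocrystal is trivialized by an Artin–Schreier–Witt covering [Pu]. So these $\mathcal L_m$ become trivial on a refinement.

The quotient of $\mathcal L$ by these finitely many factors is tame on $Q$. By convexity it is tame on the cone over $Q$, and hence on a refinement. ∎

**3.4.** Let $G_t$ be the Tannakian group of $M_t$. Refining $t$ replaces $G_t$ by a closed subgroup. So there is a *minimal* chart, for which no refinement makes the group smaller. Fix one, and put $G=G_t$ and $M=M_t$. For any refinement $t'$ and any open cone containing $v(t')$, the restriction of $M_{t'}$ to that cone still has group $G$.

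**Lemma.** — *If $G$ is solvable, Theorem 3.2 holds at $v$.*

*Proof.* Suppose $G$ is not connected. It then has a nontrivial character of finite order. By 3.3 and 2.6(iv), this character becomes a Kummer module of finite order on a refinement. It becomes trivial after we take roots of the coordinates. This contradicts minimality.

So $G$ is connected. By the Lie–Kolchin theorem, $M$ is a successive extension of modules of rank one. Apply 3.3 to each of them. ∎

If $G$ is not solvable, divide it by its largest closed normal solvable subgroup. Let $U\in\langle M\rangle$ be a faithful representation of the quotient. On every chart or cone as above, $U$ has the following two properties.

> (U1) The group of $U$ is not commutative.
>
> (U2) If a subobject $B\subset\operatorname{End}U$ has commutative commutant, then $U\in\langle B\rangle$.

For (U2), note that the kernel of the action on $B$ lies in the commutant. It is thus a commutative normal subgroup, and so it is trivial. In particular $U\in\langle\operatorname{End}U\rangle$. Hence $U$ and $\operatorname{End}U$ have the same invariants $f_{t_i}$ near the origin.

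**3.5 Proposition.** — *Theorem 3.2 holds if $v$ has height one and rational rank $n$.*

*Proof.* Suppose $G$ is not solvable, and put $P=\operatorname{End}U$. Let $f_1\ge f_2\ge\cdots$ be the subsidiary invariants of $P$ for all the derivations together. By [KX, Theorem 3.3.9], the sums $F_i=f_1+\dots+f_i$ are convex and locally polyhedral, with gradients in a fixed lattice of $\mathbb Q^n$.

We have $0\le F_i(\mathbf r)=O(|\mathbf r|)$. So on a small cone around $v(t)$, near the origin, the gradients of $F_i$ are bounded, and hence finite in number. Thus $F_i$ is the maximum of finitely many affine functions there. Those with nonzero constant term are negative near the origin. The $v(t_j)$ are linearly independent over $\mathbb Q$, so exactly one of the remaining linear forms is maximal at $v(t)$. Hence every $f_i$ is a rational linear form on a cone around $v(t)$, near the origin.

If $f_1=0$, then $U$ is tame on a refinement. By 2.6(iv), this contradicts (U1).

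Otherwise, on a smaller cone, $f_1=\dots=f_\mu>f_{\mu+1}$ for some $\mu$. Since $F_\mu$ is affine, $P$ is a direct sum separating its first $\mu$ radii ([KX, §3.4], [Xi, Theorem 4.3.6]). Let $B$ be the summand carrying the other radii. Lemma 1.3 and (U2) give $U\in\langle B\rangle$. This is impossible, because $f(B)<f(U)$. ∎

## 4. Limits of connections at a point of type 4

The results of this section concern only discs over valued fields. For a complete algebraically closed field $L$, we write $L\{y\}$ for the field of Laurent series converging on a circle whose radius is not in $|L^\times|$.

**4.1 Lemma.** — *Let $L\subset L_1$ be complete algebraically closed fields. Suppose $L_1$ is obtained from $L$ by a possibly transfinite succession of Gauss extensions, algebraic closures and completions. Consider nested discs over $L$ whose radii are bounded away from $0$. If they have no common point in $L$, they have none in $L_1$.*

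*Proof.* The intersection is open, so it suffices to treat one Gauss extension. We may assume that a common point is algebraic over the completion $H$ of $L(T)$. All roots of its minimal polynomial then lie in every disc.

The space $H$ has an orthogonal basis over $L$ containing $1$, given by Laurent or Mittag-Leffler expansions. So there is an $L$-linear contraction $H\to L$ fixing $1$. Apply it to the coefficients of the minimal polynomial. The roots of the resulting monic polynomial over $L$ again lie in every disc, a contradiction. ∎

**4.2 Proposition.** — *Let $L$ be a complete algebraically closed extension of $\mathbb Q_p$. In the open unit disc, take nested discs $D_j$ with no common point in $L$, whose radii decrease to $p^{-\gamma}>0$. For $0<u<\gamma$, let $\eta_u$ be the Gauss point of the disc of radius $p^{-u}$ which contains $D_j$ for large $j$.*

*Let $V_h$ $(h\in\mathbb N)$ be connections of rank $d$ on the closed unit disc, with $f(V_h)$ bounded at the boundary. Assume:*

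(i) *$f(V_h,\eta_u)$ converges to a limit $b(u)$, and $b(u)\to0$ as $u\to\gamma$;*

(ii) *for a dense set of $u\notin\nu(L^\times)$, the field of $\eta_u$ has a finite extension $L\{y\}$, independent of $h$, such that $f(V_h\otimes L\{y\})=0$ for all large $h$.*

*Then $b(u)=m(\gamma-u)$ near $\gamma$, with $m\le1$.*

*Proof.* **The limit.** A cyclic vector gives a norm on $V_h$ at the boundary point, for which the norm of $\partial/\partial x$ is bounded independently of $h$. By the lattice lemma [K3, 8.6.1], this norm is within a factor $2$ of the norm given by a basis on the disc. So the connection matrices may be taken uniformly bounded.

These matrices define a family over $\ell^\infty(\mathbb N,L)$ on the open unit disc. Let $V$ be its fibre at a nonprincipal ultrafilter. By Lemma 1.2, the radii of $V$ are the limits of those of $V_h$. The same holds after tensor operations and fixed pull-backs.

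Extend the field of $V$ to a complete algebraically closed field $L'$ containing a point $c\in\bigcap D_j$ and an element $\lambda$ with $\nu(\lambda)=\gamma$. Put $z=(x-c)/\lambda$. By (i), $V$ is solvable at $|z|\to1^+$. So $b(u)=m(\gamma-u)$ near $\gamma$, where $m$ is the largest slope of $V$.

**Conjugates of the limit.** Let $\iota_1,\iota_2\colon L'\to L''$ be isometric $L$-embeddings. Take $u$ as in (ii), and let $\Delta$ be a generic disc of $\eta_u$ over $L''$. We claim that
$$\iota_1V|_\Delta\cong\iota_2V|_\Delta. \tag{4.2.1}$$

The extension in (ii) gives a finite étale covering of $\Delta$ which trivializes $V_h$ for large $h$. By Lemma 1.2 it also trivializes $\iota_1V$ and $\iota_2V$. The connections of rank $d$ trivialized by this covering are semisimple, and they fall into finitely many isomorphism classes. So there is an index $a$ such that $V_h|_\Delta\cong V_a|_\Delta$ for all $h$ in a set of the ultrafilter.

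In the limit, $\operatorname{Hom}(V_a,\iota_iV)$, $\operatorname{End}V_a$ and $\operatorname{End}\iota_iV$ have the same radii at $\eta_u$. By 1.1(a), their spaces of horizontal sections on $\Delta$ have the same dimension. Semisimplicity now gives $\iota_iV|_\Delta\cong V_a|_\Delta$ for $i=1,2$, which proves (4.2.1).

**Translations.** Let $k'$ be the residue field of $L'$. Adjoin to $L$ the element $\lambda$ (if $\gamma\notin\nu(L^\times)$; otherwise take $\lambda\in L$) and lifts of a transcendence basis of $k'$ over the residue field of $L$. Let $L_1\subset L'$ be the completed algebraic closure of the result. Its residue field is $k'$, and we fix an embedding $W(k')\subset L_1$.

For a finite Galois representation $\chi$ of $k'((1/z))$, we may then take the coefficients of $W_\chi$ in $L_1$. Say that an irreducible $\chi$ *occurs* in $V$ if $0$ is a slope of $\operatorname{Hom}(W_\chi,V)$. Equivalently, there are nonzero horizontal maps $W_\chi\to V$ on the generic discs of points $\eta_u$ with $u$ arbitrarily close to $\gamma$.

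By 4.1, the $D_j$ still define a point of type 4 over $L_1$. For $a\in k'$, both $c$ and $c+\lambda[a]$ lie over this point. By amalgamation of valued fields, there are $L_1$-embeddings $\iota_1,\iota_2$ with $\iota_2(c)=\iota_1(c)+\lambda[a]$. Thus (4.2.1) shows that *the set of $\chi$ occurring in $V$ is stable under all translations $z\mapsto z+a$.*

**Conclusion.** By 2.1(a), a finite Galois extension $\Phi$ of $k'((1/z))$ makes $V$ tame. On generic discs near the boundary, $V$ is a summand of copies of the module attached to the regular representation of $\Phi$. With 2.1(b), this has two consequences. First, some $\chi$ of break $m$ occurs in $V$. Second, every $\chi$ occurring in $V$ is trivial on the wild inertia group of $\Phi$.

The quotient of the Galois group by that subgroup is topologically finitely generated. So it has only finitely many irreducible representations with image of a given order. Hence our $\chi$ of break $m$ is isomorphic to its translate by $a$, for infinitely many $a$.

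Suppose that $m>1$, and regard $\chi$ as an $\ell$-adic representation. Its local Fourier transform $\mathcal F^{(\infty,\infty')}\chi$ is nonzero and of finite rank [La, 2.4.3]. Translating $\chi$ by $a$ twists this transform by the Artin–Schreier character $\mathcal L_\psi(\pm az')$. A nonzero representation cannot be isomorphic to its twists by infinitely many characters, since each of them would embed in its endomorphisms. So $m\le1$. ∎

## 5. Semistable reduction

We prove Theorems 3.2 and 5.7 together by induction on $n$, for all ground fields at once. For fixed $n$, we first treat valuations of height one, by descending induction on the rational rank. That induction starts from Proposition 3.5.

**5.1.** Let $v$ have height one and rational rank less than $n$, and let $\Gamma\subset\mathbb R$ be its value group. Take a minimal chart $t$. Suppose that $G$ is not solvable, and let $U$ be as in 3.4. We shall reach a contradiction in 5.5.

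Choose an algebraically closed subfield $F_0\subset F$ of transcendence degree $n-1$, with value group $\Gamma$. The extension $F/F_0$ is immediate. By Kuhlmann's henselian rationality theorem [Ku], the henselization of $F_0(t)$ equals that of $F_0(x)$ for some $x$.

The set $\{v(x-c):c\in F_0\}$ has no maximum. Hence any linear factor $x-c'$ is a constant times a unit in the variable $(x-c)/a$, once $v(x-c')<v(a)<v(x-c)$. It follows that the valuation ring of the henselization is the union of the rings $k\{s,(x-c)/a\}$, where $s$ runs over the charts of $F_0$. After changing $x$, we may thus assume that $v(x)>0$ and
$$t_i=u_i\,s^{a_i},\qquad u_i\in k\{s,x\}^\times .$$

So $M$ and $U$ pull back to the product of a polyannulus in $s$ with the disc $|x|<1$. Put
$$\gamma=\sup_{c\in F_0}v(x-c).$$

Let $c\in F_0$ satisfy $v(c)>0$, and let $s'$ refine $s$ with $c\in k\{s'\}$. Then $(s',x-c)$ refines $t$. By induction on $n$, we may take $s'$ so fine that $M|_{x=c}$ is tame. For every $P\in\langle M\rangle$, the restriction $P|_{x=c}$ is then $\Sigma$-unipotent, by 2.6(iv). We always choose $s'$ in this way. Put $\mathbf w=v(s')$ and
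$$f_{s'}(\varepsilon,r)=f_{x-c}\bigl(U,(\varepsilon\mathbf w,\varepsilon r)\bigr).$$

This Gauss point lies over $\varepsilon v(t)$. So the radius of convergence in $x$ is at least $p^{-f(U,\varepsilon v(t))}$, and in particular
$$f_{s'}(\varepsilon,r)\le f(U,\varepsilon v(t))=O(\varepsilon). \tag{5.1.1}$$
These bounds are independent of $c$, $s'$ and $r$.

**5.2 Lemma.** — *Let $P\in\langle M\rangle$, and let $e_0$ be a section of $P|_{x=c}$ on a convex open region containing the segment $(0,\varepsilon]\mathbf w$. Let $e$ be its formal extension, horizontal for $\partial/\partial x$. Suppose that, over the Gauss point $\varepsilon\mathbf w$, the series $e$ converges for $\nu(x-c)>\varepsilon r$. Then $e$ converges on $A(S)$, for an open convex set $S$ containing all $\varepsilon'(\mathbf w,r')$ with $0<\varepsilon'\le\varepsilon$ and $r'>r$.*

*Proof.* Over a Gauss point $\mathbf r$ of the base, write the radius of convergence of $e$, truncated at $1$, as $p^{-g(\mathbf r)}$. The function $g$ is convex and tends to $0$ at the origin. Also $g(\varepsilon\mathbf w)\le\varepsilon r$. Take $S=\{(\mathbf r,u):u>g(\mathbf r)\}$. ∎

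If $r<v(x-c)$, then near the origin $S$ contains an open cone around $(\mathbf w,v(x-c))$. Properties (U1) and (U2) hold on that cone.

It follows that *for small $\varepsilon$ and $r<v(x-c)$, the module $U$ is not trivial on the disc $\nu(x-c)>\varepsilon r$ over the Gauss point $\varepsilon\mathbf w$.* Otherwise, a basis of $U|_{x=c}$ with constant matrices would extend to the cone, contradicting (U1). By the uniform bound on the radius in 5.1, this already forces $\gamma<\infty$.

**5.3.** We next lift the base valuation to characteristic zero. Choose $\varepsilon_0$ so that $\varepsilon_0\gamma$ and $f(U,\varepsilon_0v(t))$ are both less than $1/(2p)$. Call $\varepsilon\le\varepsilon_0$ *generic* if $\varepsilon\Gamma\cap\mathbb Q=0$.

For generic $\varepsilon$, give $F_0$ the valuation $\varepsilon v$. Adjoin a Gauss variable $T$ of valuation $1$, and let $L^\flat_\varepsilon$ be the completed algebraic closure. The ring $W(\mathcal O_{L^\flat_\varepsilon})/(p-[T])$ is the valuation ring of a complete algebraically closed field $L_\varepsilon$ [FF, §2.2]. We embed $K$ in it over $W(k)$.

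The Teichmüller map gives a multiplicative map $a\mapsto a^\sharp$, with $\nu(a^\sharp)=\varepsilon v(a)$ for $a\in F_0$. It induces an isomorphism $\mathcal O_{L_\varepsilon^\flat}/T\cong\mathcal O_{L_\varepsilon}/p$. By Lemma 4.1, and since $\varepsilon\gamma<1$, the nested discs
$$\nu(x-c^\sharp)\ge\varepsilon\,v(x-c)$$
have no common point in $L_\varepsilon$.

The fibre of $U$ at $s^\sharp$ is a connection on the open unit disc over $L_\varepsilon$. For $0<r<\gamma$, let $f(\varepsilon,r)$ be its invariant $f$ at the Gauss point $\nu(x-c^\sharp)=\varepsilon r$, for any $c$ with $v(x-c)>r$.

**Lemma.** — *For fixed $c$, $r<v(x-c)$ and generic $\varepsilon$, we have $f_{s'}(\varepsilon,r)\to f(\varepsilon,r)$ as $s'$ becomes finer.*

*Proof.* Let $v'$ be the monomial valuation on $k\{s'\}$ with weights $\mathbf w$, extended to $F_0$. Repeat the above construction with $v'$ in place of $v$. The pair $(s^\sharp,c^\sharp)$ then defines a point $\xi_{v'}$ of a Berkovich polydisc over $K$.

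Any polynomial in $[s]$ and $[c]$ over $\mathcal O_K$ has an expansion $\sum\pi^i[g_i]$. Here $\pi$ is a uniformizer, and the $g_i$ lie in the perfection of $k[s,c]$. Its valuation at $\xi_{v'}$ is $\min_i\{i\nu(\pi)+\varepsilon v'(g_i)\}$, because these numbers are distinct. Moreover $v'(g_i)=v(g_i)$ as soon as $g_i$ is monomial in $s'$. So $\xi_{v'}\to\xi_v$.

For $v'$, the point $s'^\sharp$ is the Gauss point $\varepsilon\mathbf w$. By (T), the invariant at $\xi_{v'}$ is therefore $f_{s'}(\varepsilon,r)$. Now apply Lemma 1.2. ∎

By convexity, $f_{s'}(\varepsilon,r)/\varepsilon$ is nondecreasing in $\varepsilon$. So is $f(\varepsilon,r)/\varepsilon$, and we may put
$$b(r)=\lim_{\varepsilon\to0}f(\varepsilon,r)/\varepsilon .$$
By (5.1.1), Proposition 1.4 applies to all the $f_{s'}(\cdot,r)$ with the same $\varepsilon_0$ and $\kappa$. In the limit we get
$$f(\varepsilon,r)=\varepsilon b(r)\quad\text{whenever}\quad\varepsilon b(r)>(\varepsilon/\varepsilon_0)^{1+\kappa}. \tag{5.3.1}$$

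**5.4 Proposition.** — *The function $b$ is positive on $(0,\gamma)$, and $r+b(r)$ is constant near $\gamma$.*

*Proof.* Suppose $b(r_1)=0$. Take $r_1<r_2<v(x-c)$. For some $s'$ and some $\varepsilon$, we have $f_{s'}(\varepsilon,r_1)<\varepsilon(r_2-r_1)$. By convexity this holds for all smaller $\varepsilon$. By 1.1(d), $U$ is then trivial on the disc $\nu(x-c)>\varepsilon r_2$, which contradicts 5.2.

So $b>0$. By 1.1(d), the function $r+b(r)$ is nonincreasing.

Suppose first that $b(\gamma^-)>0$. By (5.3.1), for one small generic $\varepsilon$ we have $f(\varepsilon,r)=\varepsilon b(r)$ for all $r$. The radius of convergence of a connection on a disc is locally constant at a point of type 4 [K4, Theorem 4.5.15]. This gives the claim.

Suppose now that $b(\gamma^-)=0$. We apply Proposition 4.2. Fix a generic $\varepsilon$, and put $L=L_\varepsilon$ and $\varepsilon_h=\varepsilon/p^h$. Identify $L_{\varepsilon_h}$ with $L$ by means of $a\mapsto a^{1/p^h}$ on $F_0$ and $T\mapsto T$. Choose $r_0\in\Gamma$ with $0<r_0<v(x)$.

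Let $V'_h$ be the fibre of $U$ over $L_{\varepsilon_h}$, on the disc $\nu(x)\ge\varepsilon_hr_0$. Let $V_h$ be its $h$-th antecedent. This is a connection on the fixed disc $\nu(x)\ge\varepsilon r_0$ over $L$. By the choice of $\varepsilon_0$, it exists, and its radius of convergence exceeds $p^{-1/p}$ everywhere.

The inverse image under $\varphi$ of a disc of radius $R\ge p^{-1/p}$ is a single disc of radius $R^{1/p}$. So at each step the radius of convergence is raised to the $p$-th power, at every point. Therefore
$$f(V_h,\eta_{\varepsilon r})=p^hf(\varepsilon_h,r)\longrightarrow\varepsilon b(r).$$
After rescaling the disc, this is condition (i) of 4.2.

For condition (ii), take $r_0<r<v(x-c)$ with $\varepsilon r\notin\varepsilon\Gamma+\mathbb Q$. The Gauss valuation of radius $r$ around $c$ dominates $k\{s,x\}$. Extend it to a valuation $v_r$ of $F$. This valuation has height one, residue field $k$, and larger rational rank than $v$. By induction, $U$ becomes tame on some chart $t'$ at $v_r$ which refines $t$.

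The $t'_i$ lie in a finite extension of $\widehat F_0\{x-c\}$. Such an extension has the form $\widehat F_0\{y\}$ [Te, §6.3]. Write $x=X(y)$ and $t_i'=T_i(y)$.

Apply $\sharp$ to the coefficients of these series, at the scale $\varepsilon_h$, and call the results $X_h$ and $T_{i,h}$. This operation preserves Gauss norms. It respects sums and products up to a relative error $|p|$. So by (T), the module $X_h^*V'_h$ is the pull-back along $(T_{i,h})$ of $U$ on the chart $t'$. For large $h$, this map lands in the region where $U$ is tame. Hence $f(X_h^*V'_h)=0$.

Over $L$ we have $X_h(y)^{p^h}\equiv X_0(y^{p^h})\pmod p$. The radius of convergence of $V_h$ exceeds $|p|$, so the Taylor isomorphism gives
$$X_h^*V'_h\cong(\varphi^h)^*X_0^*V_h .$$
Since $f(X_0^*V_h)<1/p$, we conclude from 1.1(c) that $f(X_0^*V_h)=0$ for large $h$. The series $X_0$ does not depend on $h$, so (ii) holds.

Proposition 4.2 now gives $b(r)=m(\gamma-r)$ near $\gamma$, with $m\le1$. As $r+b(r)$ is nonincreasing, $m=1$. ∎

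**5.5. End of the proof in height one.** Choose $r_1<r_2<r_3<r_4<v(x-c)$ in the range where $r+b(r)$ is constant. Fix a small $\delta>0$. By (5.3.1), Lemma 5.3 and Proposition 1.4, we can choose $s'$ so that each $f_{s'}(\cdot,r_i)$ is linear near $0$, with slope within $\delta$ of $b(r_i)$.

Take $\varepsilon$ small, and let $H$ be the field of the Gauss point $\varepsilon\mathbf w$. Consider $P=\operatorname{End}U$ on the disc over $H$. It has the same invariant $f$ as $U$. The convex function $u+f(u)$ has slopes in a fixed discrete group, and its values at the four points $\varepsilon r_i$ differ by at most $2\varepsilon\delta$. For small $\delta$, it is therefore constant on $[\varepsilon r_2,\varepsilon r_3]$.

Choose $r'\in(r_2,r_3)$ such that all the $f_i$ of $P$ are affine near $\varepsilon r'$. By 1.1(e), on the disc $\nu(x-c)>\varepsilon r'$ there is a horizontal projector $e$ onto a summand $B\subset P$. Just inside the boundary, $B$ is exactly the part with $f<f(U)$. By Lemma 1.3, the commutant of $B$ is commutative. By 1.1(d),
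$$f_{x-c}(B)<f_{x-c}(U)\quad\text{at }\varepsilon(\mathbf w,r_3). \tag{5.5.1}$$

The projector $e$ is also horizontal for the derivations of the base. Indeed, its derivatives are horizontal for $\partial/\partial x$ and exchange the two summands, so they vanish. Thus $e_0=e|_{x=c}$ is a horizontal section, over $H$, of a module with constant matrices.

Such a section has Laurent polynomials in $s'$ as coordinates. To see this, let the roots of unity of order prime to $p$ act on the variables $s'$. They act diagonalizably on the finite dimensional space of horizontal sections. An eigenfunction in $H$ has a monomial as leading term, and its character determines that monomial. Subtracting leading terms repeatedly, we see that the eigenfunction is itself a multiple of that monomial.

So Lemma 5.2 applies to $e_0$. It makes $B$ a subobject of $P$ on a convex region containing $\varepsilon'(\mathbf w,r_3)$ and $\varepsilon'(\mathbf w,v(x-c))$ for all $\varepsilon'\le\varepsilon$. By (U2), $U\in\langle B\rangle$ on a cone containing both rays. Hence $f_{x-c}(U)\le f_{x-c}(B)$ on the ray of $(\mathbf w,r_3)$, near the origin.

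On that ray, the first function is linear and the second is convex, and both vanish at the origin. This contradicts (5.5.1). So $G$ is solvable, and Theorem 3.2 holds in height one.

**5.6. Valuations of greater height.** Let $v$ have height at least two, and let $v_1$ be its coarsening of height one. Choose $a\in F$ with $v(a)>0$ and $v_1(a)=0$. Then $v_1$ is trivial on the algebraic closure $k'$ of $k(a)$ in $F$.

Apply Theorem 5.7 in dimension $n-1$ over $k'$, as Lemma 2.3 permits. Spread the result over a smooth curve with function field in $k'$. We get a smooth $k$-variety, proper over that curve, on which $v_1$ has a centre. Along its normal crossing boundary, $E$ has $\Sigma$-unipotent monodromy, because the generic transversal curves are unchanged by spreading out.

Choose an affine neighbourhood of that centre. Choose a chart at $v$ in which $a$, generators of the affine ring, and an equation of the boundary are monomial. Write the chart as $(t_1,\dots,t_e,u_1,\dots,u_m)$, where $v_1(t_i)>0$ and $v_1(u_j)=0$. We may assume $e,m\ge1$.

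Let $Y$ be a sufficiently small étale neighbourhood of the origin in these coordinates. Away from $u_1\cdots u_m=0$, it maps to the chosen affine variety. By 2.6(iii), $E$ has $\Sigma$-unipotent monodromy along each $t_i=0$. Take an integer $N\ge1$ as in 2.6(ii), and put $g=(u_1\cdots u_m)^N$.

Restrict $E$ to the subvariety $t_1=\dots=t_e=g$, which has dimension $m<n$. By induction, the restriction is tame on some refinement $s$ of $u$. Put $t'_i=t_i/g$. Then $(t',s)$ is a chart at $v$. Let $Y'$ be the corresponding base change of $Y$. It contains the whole affine space $\{s=0\}$, with coordinates $t'$.

Consider the point $t'=(1,\dots,1)$, $s=0$ of $Y'$. By 2.6(ii), the Taylor series in the directions $t'$ converges on $|t'_i-1|<1$. So the local module at this point is the pull-back of its restriction to $t'=(1,\dots,1)$, and it is tame.

By 2.6(i), $E$ has $\Sigma$-unipotent monodromy along the divisors $s_j=0$ through this point. These divisors also pass through the origin $t'=0$, $s=0$. By 2.6(iii), the same holds along each $t'_i=0$. So the local module at the origin is tame, by 2.6(i). This proves Theorem 3.2. ∎

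**5.7 Theorem.** — *Let $k$ be perfect, and let $E$ be an isocrystal with exponents in $\Sigma$ on an integral variety $X$. There is a generically étale alteration $X'\to X$, with $X'$ the complement of a strict normal crossing divisor in a smooth projective variety $\overline X'$, such that $E|_{X'}$ extends to a locally free log convergent isocrystal on $\overline X'$ with exponents in $\Sigma$.*

*Proof.* By 2.5(c), it suffices to obtain $\Sigma$-unipotent monodromy along the boundary. This property is insensitive to extension of the ground field. Also, an alteration over $\bar k$ descends to a finite extension of $k$. So we may assume $k=\bar k$. Choose a compactification $\overline X$ whose boundary is the support of a Cartier divisor.

Let $v$ be a valuation of $F$ with residue field $k$. By 3.2 and 2.6(i), $v$ has a centre on a smooth affine variety $Y_v$ with a normal crossing boundary $D_v$, along which $E$ has $\Sigma$-unipotent monodromy. Every valuation of $F/k$ specializes to such a $v$, and the space of all valuations is quasi-compact. So there are finitely many $Y_v$ such that every valuation has a centre on one of them.

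By [dJ], there is a smooth projective $Y$ dominating $\overline X$ and compactifications $\overline Y_v$ of these $Y_v$. We may choose it with a strict normal crossing divisor $D$ containing the inverse images of $\overline X\setminus X$, of the $D_v$, and of the $\overline Y_v\setminus Y_v$. Each point of $Y$ maps into some $Y_v$. By 2.6(iii), $E$ has $\Sigma$-unipotent monodromy along $D$.

It remains to remove inseparability. Let $F'$ be the separable closure of $k(X)$ in $k(Y)$. Choose a power $q$ of $p$ with $k(Y)^q\subset F'$. Take a generically étale alteration $(\overline X',D')$ of a model of $F'$. We choose it to dominate $\overline X$ and the Frobenius twist of $(Y,D)$ with function field $k(Y)^q$.

The variety obtained from $\overline X'$ by extracting $q$-th roots maps to $Y$. So the local modules on $\overline X'$ become tame after pull-back by $t_i\mapsto t_i^q$. By 1.1(c), they were already tame. Apply 2.6(i), and let $X'$ be the inverse image of $X$. ∎

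**5.8 Remark.** — Every curve in $X$ lifts to $X'$ after a finite covering. By Christol's transfer theorem, $E$ therefore has exponents in the admissible group spanned by the finitely many exponents of its logarithmic extension. This group is countable. The same argument shows that the hypothesis of Theorem 5.7 is necessary.

## 6. Cohomological operations

In this section $k$ is again only perfect. We deduce finiteness from semistable reduction, and then use finiteness to control the exponents of direct images.

**6.1.** A variety is *realizable* if it embeds in a proper smooth formal scheme over $\mathcal O_K$. We use Caro's overholonomic complexes on such varieties, without Frobenius structure [Car]. On a smooth variety, the functor $\mathrm{sp}_+$ identifies isocrystals with certain arithmetic $\mathscr D$-modules. It is compatible with pull-backs, duals and tensor products, up to shifts.

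Every overholonomic complex admits a stratification by smooth subvarieties such that its extraordinary restrictions to the strata have isocrystals as cohomology. We say that the complex *has exponents in $\Sigma$* if these isocrystals do, for some such stratification. These complexes form a category $D^b_\Sigma(X/K)$.

We use the following theorem of Caro [Car], which rests on [CT, 2.3.13].

> For each group $\Sigma$ of non-Liouville numbers, there is a class $\mathcal Q(\Sigma)$ of overholonomic complexes, stable under the six operations and base change, which contains the isocrystals acquiring $\Sigma$-unipotent monodromy on a generically étale alteration.

The operations are exact, so we may take $\mathcal Q(\Sigma)$ to be triangulated. By Theorem 5.7, it contains every isocrystal with exponents in $\Sigma$ on a smooth realizable variety. Hence $D^b_\Sigma\subset\mathcal Q(\Sigma)$.

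**6.2 Theorem.** — *If $E$ has exponents in $\Sigma$ on a variety $X$, then $H^i_{\rm rig}(X,E)$ is finite dimensional for all $i$.*

*Proof.* Let $X=\mathbb A^n$. By 6.1, $\mathrm{sp}_+E$ is a coherent $\mathscr D^\dagger$-module on the formal projective space. Its push-forward to the point is coherent, and it computes rigid cohomology up to a shift ([Ber, 4.3.6.3], [Abe, §3]). This proves the theorem for $\mathbb A^n$. By push-forward, it follows for finite étale coverings of $\mathbb A^n$.

Every smooth variety is covered by open subsets of this kind [K6]. In the Čech spectral sequence of such a covering, $H^i$ involves only $H^i$ of these subsets and $H^j$ of their intersections for $j<i$. The smooth case follows by induction on $i$.

In general, take a proper hypercovering by smooth varieties [dJ], and use cohomological descent [Ts]. ∎

The next two lemmas recover exponents from finiteness.

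**6.3 Lemma.** — *Let $P$ be a tame module over the Robba ring of $K$, with $H^1(\mathcal R,P)$ finite dimensional. Then no entry of an exponent of $P$ is Liouville.*

*Proof.* First assume $H^0(\mathcal R,P)=0$. Choose a basis $e_1,\dots,e_d$ on an annulus $\delta\le|\tau|<1$ on which $P$ is tame. Fix $\rho_0\in(\delta,1)$.

Given $(\beta_i)\in\mathbb Z_p^d$, let $e_{h,i}$ be the projection of $e_i$ to the $\beta_i$-eigenspace of $\mu_{p^h}$. By multilinearity, we can choose the digits of the $\beta_i$ successively so that $|e_{h,1}\wedge\dots\wedge e_{h,d}|_{\rho_0}\ge1$ for all $h$. This is the usual construction of an exponent.

On every closed subannulus, $|e_{h,i}|=O(p^{dh})$. Together with the bound on the exterior product and log-convexity, this gives $|e_{h,i}|_\rho^{-1}=O(p^{Nh})$ for $\rho_0\le\rho<1$, with $N$ independent of $\rho$.

We claim that $\langle\beta_i\rangle_h/h\to\infty$. If not, for infinitely many $h$ there is an integer $n_h\equiv\beta_i\pmod{p^h}$ with $n_h=O(h)$. The section $w_h=\tau^{-n_h}e_{h,i}$ is invariant under $\mu_{p^h}$. After increasing $N$, we have $|w_h|_J=O(p^{Nh})$ on every closed interval of radii $J$, and $|w_h|_\rho^{-1}=O(p^{Nh})$ for every $\rho\ge\rho_0$.

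Put $D=\tau\,d/d\tau$. The Taylor series $\sum_l\binom Dlw_h\,(z-1)^l$ is invariant under $z\mapsto\zeta z$ for $\zeta\in\mu_{p^h}$, so it is a function of $z^{p^h}$. By the Dwork–Robba bound, on the disc $|z^{p^h}-1|\le p^{-1}$ its norm is $O(p^{dh})|w_h|_J$. Applying $(z\,d/dz)^j$ at $z=1$, we get
$$|D^jw_h|_J=O\bigl(p^{(N+d-j)h}\bigr).$$

On the other hand, $D^j$ is injective on $P$, with finite dimensional cokernel. Apply the open mapping theorem for inductive limits of Fréchet spaces. It gives $\rho\ge\rho_0$ and $J$ such that $|w|_\rho=O(|D^jw|_J)$ for all sections $w$ on $\delta\le|\tau|<1$. For $j>2N+d$ this is a contradiction, and the claim follows.

In general, divide $P$ by its largest unipotent submodule. The quotient has $H^0=0$ and finite dimensional $H^1$. So any exponent $(\alpha_i)$ of $P$ is weakly equivalent to $(0,\dots,0,\beta_1,\dots)$, with the $\beta_i$ as above. Hence there is a constant $c>0$ such that, for every $C$ and all large $h$, no $\langle\alpha_i\rangle_h$ lies in $(ch,Ch]$.

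Suppose that $\alpha_i$ is Liouville. Then there are $C\ge2c$ and arbitrarily large integers $n=\langle\alpha_i\rangle_h\le Ch$. For $h'=\lceil n/C\rceil$ we get $\langle\alpha_i\rangle_{h'}=n\in(ch',Ch']$, a contradiction. ∎

**6.4 Lemma.** — *Let $\Theta\subset\mathbb Z_p\setminus\mathbb Z$ be a countable set of non-Liouville numbers. There is a Liouville number $\lambda$ such that $\langle a\lambda+\theta\rangle_h/h\to\infty$ for all $a\in\mathbb Z\setminus\{0\}$ and all $\theta\in\Theta$.*

*Proof.* In this proof $|\cdot|$ is the archimedean absolute value. Enumerate the pairs as $(a_i,\theta_i)$. Start from a large integer $\lambda_0$.

Given $\lambda_{j-1}$, put $e_j=\lambda_{j-1}$. For $i\le j$, let $m_{ij}$ be a residue of $\theta_i$ modulo $p^{3e_j}$ of least absolute value. Choose $\lambda_j=\lambda_{j-1}+p^{e}$, with $e_j\le e\le2e_j$, such that
$$|m_{ij}+a_i\lambda_j|\ge|m_{ij}|/2\qquad(i\le j).$$
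Each $i$ excludes at most three values of $e$, so this choice is possible.

The limit $\lambda$ is not an integer, and $\lambda\equiv\lambda_j\pmod{p^{\lambda_j}}$. So $\lambda$ is Liouville.

Fix $i$. Suppose that $a_i\lambda+\theta_i\equiv n\pmod{p^h}$, with $n=O(h)$, for arbitrarily large $h$. Choose $j$ with $e_j<h\le e_{j+1}$.

- If $h\le3e_j$, then $\theta_i\equiv n-a_i\lambda_{j-1}\pmod{p^{e_j}}$. So $\langle\theta_i\rangle_{e_j}=O(e_j)$.
- If $h>3e_j$, then $n-a_i\lambda_j$ is congruent to $\theta_i$ modulo $p^h$, and it has size $O(p^{2e_j})$. So it equals $m_{ij}$ for large $j$. Hence $\langle\theta_i\rangle_h\le|m_{ij}|\le2|n|=O(h)$.

Both cases contradict the hypothesis on $\theta_i$. ∎

**6.5 Theorem.** — *On realizable varieties, the categories $D^b_\Sigma(X/K)$ are stable under $g_+$, $g_!$, $g^+$, $g^!$, duality and tensor product. For smooth $X$, they contain every isocrystal with exponents in $\Sigma$.*

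*Proof.* The second statement was shown in 6.1. Let $\mathscr E$ be the result of applying one of the operations to objects of $D^b_\Sigma$. By Remark 5.8, we may assume that $\Sigma$ is countable. By 6.1, $\mathscr E$ lies in $\mathcal Q(\Sigma')$ for *every* admissible $\Sigma'\supset\Sigma$. In particular it is overholonomic. To check its exponents, we may assume that $k$ is algebraically closed.

Take a smooth affine curve $C$ mapping to a stratum of $\mathscr E$. Let $E$ be the direct sum of the cohomology isocrystals of the restriction of $\mathscr E$ to $C$. Fix a point at infinity, with a parameter $\tau$. By 2.1(a), after replacing $C$ by an open subset of a covering, we may assume that the local module $P$ is tame and that $\tau$ is a unit on $C$.

For $a,b\ge0$ and $\beta\in\Sigma'$, put
$$E'=E^{\otimes a}\otimes(E^\vee)^{\otimes b}\otimes\tau^\beta .$$
This is the direct sum of the cohomology objects of a complex in $\mathcal Q(\Sigma')$. On an affine curve, the hypercohomology spectral sequence has only two columns. So $H^*_{\rm rig}(C,E')$ is finite dimensional, and the same holds for $E'^\vee$.

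Now use Crew's exact sequence and duality [Cr, §§7–9]:
$$H^1_{\rm rig}(C,E')\to\bigoplus_{\text{points at }\infty}H^1(\mathcal R,E')\to H^2_{{\rm rig},c}(C,E').$$
The last term is the cokernel of the transpose of the connection on $E'^\vee$. That connection has finite dimensional cokernel, so it is strict. By the Hahn–Banach theorem, the last term is dual to $H^0_{\rm rig}(C,E'^\vee)$. Thus $H^1(\mathcal R,E')$ is finite dimensional, and Lemma 6.3 applies to every $E'$.

Apply it first to $\operatorname{End}P$. The exponents of $P$ then have no Liouville differences. By 2.1(d), $P$ is a successive extension of Kummer modules $\tau^\alpha$. Fix such an $\alpha$. Applying the lemma with arbitrary $a,b$ and with $\beta\in\Sigma$, we see that $\Sigma+\mathbb Z\alpha$ contains no Liouville number.

Suppose that $\alpha\notin\Sigma$. Take $\lambda$ as in Lemma 6.4, for $\Theta=(\Sigma+\mathbb Z\alpha)\setminus\mathbb Z$. Put
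$$\Sigma'=\bigl(\mathbb Q\Sigma+\mathbb Q(\lambda-\alpha)\bigr)\cap\mathbb Z_p .$$
Every element of $\Sigma'\setminus\Sigma$ has a multiple of the form $a\lambda+\theta$, with $a\ne0$ and $\theta\in\Theta$. So $\Sigma'$ is admissible.

But $P\otimes\tau^{\lambda-\alpha}$ has the Liouville exponent $\lambda$, which contradicts Lemma 6.3. Hence $\alpha\in\Sigma$, and $\mathscr E$ has exponents in $\Sigma$. ∎

**6.6 Remark.** — For $\Sigma=\mathbb Z_{(p)}$, Theorem 6.5 is a monodromy theorem with coefficients: quasi-unipotence along curves is preserved by all six operations, with no Frobenius structure present. We do not know whether the method extends to Liouville exponents so as to give tameness after an alteration. The non-Liouville hypothesis enters through Proposition 2.6.
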